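\documentclass{amsproc}

\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\Hil}{\mathcal H}
\newcommand{\U}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}

\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem*{claim}{Claim}

\numberwithin{equation}{section}

\begin{document}

\title[The Shilov boundary of $H^\infty$]{The Shilov boundary of $H^\infty$ on a complex manifold is extremally disconnected}
\author{Claude}
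\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the Shilov boundary of the algebra of bounded holomorphic functions on any connected complex manifold is extremally disconnected. This extends Gamelin's theorem for plane domains to all Riemann surfaces and to all dimensions. We also show that every strictly positive continuous function on the Shilov boundary is the modulus of a bounded holomorphic function, and that the approximation theorems of Douglas--Rudin and Marshall hold in the same generality for the functions that are unimodular on the Shilov boundary.
\end{abstract}

\maketitle

\section{Introduction}

The bounded analytic functions on the unit disk form a Banach algebra whose Shilov boundary is known explicitly: it is the maximal ideal space of $L^\infty$ of the circle. In particular it is extremally disconnected, which means that the closure of every open set is open. The algebra is also rich in functions of modulus one on this boundary, namely the inner functions. Their quotients approximate all unimodular functions, by a theorem of Douglas and Rudin \cite{dr}, and their convex combinations are dense in the unit ball, by a theorem of Marshall \cite{marshall}.

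These facts rest on boundary values and on the construction of outer functions. The Shilov boundary, however, is defined for the bounded holomorphic functions on any complex manifold, where neither tool need be available. One is thus led to ask how much of the picture survives and, first of all, whether the Shilov boundary is always extremally disconnected.

For plane domains this was proved by Gamelin \cite{gamelin} in 1974. For the problem on Riemann surfaces we refer to Hayashi \cite{hayashi2}. It cannot be separated from the problem in several variables, because Hayashi has found a Riemann surface whose algebra of bounded analytic functions is isomorphic to that of the bidisk, see \cite{hayashi1}. To the best of our knowledge the question has remained open in both settings.

In several variables the classical results show mainly that the analogy with the disk breaks down. Range \cite{range} proved that for the polydisk a nowhere dense part of the maximal ideal space of $L^\infty$ already defines a boundary, and Cupillari \cite{cupillari} did the same for strictly pseudoconvex domains. Kon \cite{kon} showed that the inner functions on the polydisk generate a proper closed subalgebra, so that Marshall's theorem is false there in its literal form. Non-approximation theorems for the ball can be found in \cite[Chapter 13]{rudin2}.

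Here we answer the question affirmatively for every connected complex manifold, see Theorem \ref{main}. We show moreover that the modulus of a bounded holomorphic function on the Shilov boundary can be any strictly positive continuous function. The theorems of Douglas--Rudin and Marshall also hold on every such manifold, provided that inner functions are replaced by functions of modulus one on the Shilov boundary. Our substitute for an outer function is a farthest point of a convex set of holomorphic functions, with respect to an auxiliary Hilbert space norm. We perturb such a point by high powers of a peaking function, and find that it must satisfy the constraints defining the set with equality.

Consequences for peak points and for interpolation are derived in Section \ref{properties}. There we also show that, for the ball and the polydisk in dimension at least two, the Shilov boundary is nevertheless not homeomorphic to the maximal ideal space of any $L^\infty$-space.

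\section{Notation and a short review of classical results}\label{recap}

We write $\D$ for the unit disk and $\T$ for the unit circle. Throughout, $\Omega$ is a connected, second countable complex manifold, and $H^\infty = H^\infty(\Omega)$ is the algebra of bounded holomorphic functions on $\Omega$ with the supremum norm $\|\cdot\|$. Its \emph{Shilov boundary} $S$ is the smallest closed subset of the maximal ideal space on which every Gelfand transform attains its maximum modulus. We use the same letter for a function and its Gelfand transform, and so regard $H^\infty$ as a closed subalgebra of $C(S)$. If $H^\infty = \C$, then $S$ is a point. We exclude this case from now on.

\begin{definition}
A function $u \in H^\infty$ is called \emph{Shilov-inner} if $|u| = 1$ on $S$. The set of all such functions is denoted by $\U$.
\end{definition}

On the disk these are the usual inner functions, and the results mentioned in the introduction read as follows, see \cite[Chapter 10]{hoffman}, \cite{dr} and \cite{marshall}. They serve as a model and will not be used in the proofs.

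\begin{theorem}\label{disk}
Let $\Omega = \D$. Then $S$ is the maximal ideal space of $L^\infty(\T)$. Every unimodular function in $L^\infty(\T)$ is a uniform limit of quotients of inner functions, and the closed unit ball of $H^\infty$ is the norm closed convex hull of the inner functions.
\end{theorem}

For general $\Omega$ we use only the minimality of $S$. If $W \subset S$ is open and non-empty, then $S \setminus W$ is not a boundary. After passing to a power we therefore find a non-constant $h \in H^\infty$ with
\begin{equation}\label{peak}
\|h\| = 1 \quad\text{and}\quad |h| \leq \tfrac12 \ \text{ on } S \setminus W.
\end{equation}
We then say that $h$ \emph{peaks in} $W$. Note that $|h| = 1$ at some point of $W$, while $|h| < 1$ on $\Omega$ by the maximum principle. Two elementary consequences will be needed.

\begin{lemma}\label{local}
Let $V \subset S$ be open and non-empty.
\begin{itemize}
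\item[(i)] If $g \in H^\infty$ vanishes on $V$, then $g = 0$.
\item[(ii)] Let $\varphi\colon V \to \C$ and $\psi\colon V \to \R$ be continuous, and let $(f_j)$ be a bounded sequence in $H^\infty$ which converges to $f \in H^\infty$ pointwise on $\Omega$. If $|f_j - \varphi| \leq \psi$ on $V$ for all $j$, then $|f - \varphi| \leq \psi$ on $V$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), let $h$ peak in $V$. Then $\|gh^N\| \leq 2^{-N}\|g\|$ for all $N$. Hence $g$ vanishes on the non-empty open set $\{z \in \Omega : |h(z)| > \frac12\}$, and so on all of $\Omega$.

For (ii), fix $x \in V$ and $\eps > 0$, and put $c = \varphi(x)$. Choose an open neighborhood $W \subset V$ of $x$ on which
$$|\varphi - c| + \psi \leq \psi(x) + \eps \quad\text{and}\quad |f - c| \geq |f(x) - c| - \eps.$$
Let $h$ peak in $W$, and take $N$ so large that $2^{-N}\|f_j - c\| \leq \eps$ for all $j$. Estimating separately on $W$ and on $S \setminus W$, we get $\|(f_j - c)h^N\| \leq \psi(x) + \eps$. This norm is also the supremum over $\Omega$, so the same bound holds for $(f-c)h^N$. Evaluation at a point of $W$ where $|h| = 1$ gives $|f(x) - c| \leq \psi(x) + 2\eps$, and $\eps$ was arbitrary.
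\end{proof}

Our main tool is a theorem of Edelstein \cite{edelstein}. It holds in all uniformly convex Banach spaces, but we state only the case that we need.

\begin{theorem}[Edelstein]\label{farthest}
Let $K$ be a non-empty, closed and bounded subset of a Hilbert space $\Hil$ with norm $\|\cdot\|_2$. Then for a dense set of $y \in \Hil$ there exists $f \in K$ such that $\|g - y\|_2 \leq \|f - y\|_2$ for all $g \in K$.
\end{theorem}

Suppose that $f$ and $y$ are as in the theorem and that both vectors $f + a \pm b$ lie in $K$. The parallelogram law gives $\|f + a - y\|_2^2 + \|b\|_2^2 \leq \|f - y\|_2^2$, and therefore
\begin{equation}\label{curved}
\|b\|_2^2 \leq 2\,\|f - y\|_2\,\|a\|_2 .
\end{equation}

\section{The theorem on complex manifolds}

We can now state our main result.

\begin{theorem}\label{main}
Let $\Omega$ be a connected complex manifold which carries a non-constant bounded holomorphic function, and let $S$ be the Shilov boundary of $H^\infty(\Omega)$. Then the following statements hold.
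\begin{itemize}
\item[(i)] The space $S$ is extremally disconnected.
\item[(ii)] Let $\varphi\colon S \to \C$ and $\psi\colon S \to (0,\infty)$ be continuous, and suppose that $|f_0 - \varphi| < \psi$ on $S$ for some $f_0 \in H^\infty$. Then there exists $f \in H^\infty$ with
$$|f - \varphi| = \psi \quad\text{on } S,$$
and $f$ can be chosen to agree with $f_0$ on any given finite subset of $\Omega$.
\item[(iii)] Every continuous function $S \to \T$ is a uniform limit of quotients $v/u$ with $u, v \in \U$.
\item[(iv)] The closed unit ball of $H^\infty$ is the norm closed convex hull of $\U$.
\end{itemize}
\end{theorem}

\begin{remark}\label{moduli}
For $\varphi = f_0 = 0$, statement (ii) says that every strictly positive continuous function on $S$ is the modulus of a function in $H^\infty$. Unlike on the disk, this function cannot always be chosen invertible, see Example \ref{noninv}.
\end{remark}

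\begin{proof}[Proof of Theorem \ref{main}]
We begin with a stronger form of (ii), from which (i) will follow as well.

\begin{claim}
Let $V \subset S$ be open and dense, let $\varphi\colon V \to \C$ and $\psi\colon V \to \R$ be bounded and continuous, and let $Z \subset \Omega$ be finite. Suppose that $|f_0 - \varphi| \leq \psi - \delta$ on $V$ for some $f_0 \in H^\infty$ and some $\delta > 0$. Then there exists $f \in H^\infty$ with $f = f_0$ on $Z$ and $|f - \varphi| = \psi$ on $V$.
\end{claim}

Replacing $\varphi$ by $\varphi - f_0$, we may assume that $f_0 = 0$, so that
\begin{equation}\label{slack}
|\varphi| \leq \psi - \delta \quad\text{on } V.
\end{equation}
Fix a dense sequence $(\omega_k)_{k \geq 1}$ in $\Omega$. The map $g \mapsto (g(\omega_k))_k$ embeds $H^\infty$ into the Hilbert space $\Hil$ of sequences that are square summable with the weights $2^{-k}$, and
$$\|g\|_2^2 = \sum_{k=1}^\infty 2^{-k}|g(\omega_k)|^2 \leq \|g\|^2.$$
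Consider the set
$$K = \{g \in H^\infty : g = 0 \text{ on } Z \text{ and } |g - \varphi| \leq \psi \text{ on } V\}.$$
It contains $0$, and it is bounded in $H^\infty$ because $V$ is dense in $S$. It is also closed in $\Hil$. Indeed, if a sequence in $K$ converges in $\Hil$, then by Montel's theorem a subsequence converges pointwise on $\Omega$ to a function in $H^\infty$. This function is the limit in $\Hil$, and it belongs to $K$ by Lemma \ref{local}(ii). We may thus choose $y \in \Hil$ and $f \in K$ as in Theorem \ref{farthest}.

Suppose that $|f - \varphi| < \psi$ at some point of $V$. Then there are $\eta \in (0,1]$ and a non-empty open set $W \subset V$ such that $|f - \varphi| \leq \psi - \eta$ on $W$. Let $h$ peak in $W$, and choose $\theta \in [\frac12, 1)$ with $|h| \leq \theta$ on $Z$. The restriction map $H^\infty \to \C^Z$ has finite dimensional range, and hence a bounded linear right inverse on that range. So there are functions $p_N \in H^\infty$ and a constant $C$, independent of $N$, with
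$$p_N = h^N \ \text{ on } Z \quad\text{and}\quad \|p_N\| \leq C\theta^N.$$
The function $g_N = \eta(h^N - p_N)$ vanishes on $Z$. We have $|g_N| \leq \eta + C\theta^N$ on $W$ and, by \eqref{peak}, $|g_N| \leq (C+1)\theta^N$ on $S \setminus W$. It follows that
$$|f \pm g_N - \varphi| \leq \psi + (C+1)\theta^N \quad\text{on } V.$$
Put $t_N = (C+1)\theta^N/\delta$, and let $N$ be so large that $t_N \leq \frac12$. Using \eqref{slack} we obtain, on $V$,
$$\big|(1 - t_N)(f \pm g_N) - \varphi\big| \leq (1 - t_N)(\psi + \delta t_N) + t_N(\psi - \delta) \leq \psi.$$
Thus both functions $(1 - t_N)(f \pm g_N)$ lie in $K$. Inequality \eqref{curved}, with $a = -t_N f$ and $b = (1 - t_N)g_N$, now yields
$$\tfrac14\|g_N\|_2^2 \leq 2\,t_N\,\|f - y\|_2\,\|f\|_2 .$$
Since $h^N = g_N/\eta + p_N$, there is a constant $C'$ such that
$$2^{-k}|h(\omega_k)|^{2N} \leq \|h^N\|_2^2 \leq C'\theta^N$$
for all $k$ and all large $N$. Taking $N$-th roots and letting $N \to \infty$, we find that $|h(\omega_k)|^2 \leq \theta$ for every $k$. Hence $\|h\|^2 \leq \theta < 1$, contrary to \eqref{peak}. This proves the claim.

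Statement (ii) is the case $V = S$ of the claim, where $\delta$ exists by compactness. To prove (i), let $O \subset S$ be open. We apply the claim to the dense open set $V = O \cup (S \setminus \overline{O})$, with $\varphi = f_0 = 0$, with $\psi = 1$ on $O$ and with $\psi = 2$ on $S \setminus \overline{O}$. The resulting function $f$ is continuous on $S$, so $|f| = 1$ on $\overline{O}$ and $|f| = 2$ elsewhere. Therefore $\overline{O} = \{x \in S : |f(x)| < 2\}$ is open.

We turn to (iii). The quotients of Shilov-inner functions form a multiplicative group, and so does their uniform closure. By (i), the clopen sets form a base of the topology of $S$. Every continuous function $S \to \T$ is thus a uniform limit of locally constant ones. Each of these is a finite product of functions of the form
\begin{equation}\label{step}
\alpha\chi_E + \chi_{S \setminus E}, \qquad E \subset S \text{ clopen}, \quad \alpha \in \T \setminus \{1\}.
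\end{equation}
It therefore suffices to approximate the function \eqref{step}.

We first construct an invertible function whose modulus distinguishes $E$ from its complement. Let $D_+$ and $D_-$ be the open disks of radius $\sqrt2$ with centers $1$ and $-1$, and put $G = D_+ \cup D_-$. The two boundary circles meet orthogonally at $\pm i$. We apply (ii) with $\varphi = \chi_E - \chi_{S \setminus E}$, $\psi = \sqrt2$ and $f_0 = 0$. This gives a function $\lambda \in H^\infty$ which vanishes at some point of $\Omega$ and satisfies
\begin{equation}\label{circles}
\lambda(E) \subset \partial D_+ \quad\text{and}\quad \lambda(S \setminus E) \subset \partial D_- .
\end{equation}
Since $0$ lies on neither circle, $\lambda$ is not constant. For every polynomial $p$ we have $\|p \circ \lambda\| \leq \max_{\overline{G}}|p|$, and $\overline{G}$ is polynomially convex because its complement is connected. Hence $\lambda(\Omega) \subset \overline{G}$, and the open mapping theorem gives $\lambda(\Omega) \subset G$.

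Define
$$L(\zeta) = \frac12 + \frac{4}{\pi}\arctan\zeta = \frac12 + \frac{2}{\pi i}\log\frac{1 + i\zeta}{1 - i\zeta},$$
using the principal branch. This function is holomorphic in a neighborhood of $\overline{G} \setminus \{\pm i\}$, and its real part is constant on each open circular arc from $i$ to $-i$. The constant can be read off at the point where the arc crosses the real axis. As $\tan\frac{\pi}{8} = \sqrt2 - 1$ and $\tan\frac{3\pi}{8} = \sqrt2 + 1$, we get $-1 < \Re L < 2$ on $G$ and
\begin{equation}\label{levels}
\Re L \in \{0, 2\} \text{ on } \partial D_+ \setminus \{\pm i\}, \qquad \Re L \in \{-1, 1\} \text{ on } \partial D_- \setminus \{\pm i\}.
\end{equation}
For a parameter $\rho \geq 2$ let $F = \rho^{L \circ \lambda}$. This is a holomorphic function on $\Omega$ with values in the annulus $R = \{w : \rho^{-1} \leq |w| \leq \rho^2\}$. In particular, $F$ and $1/F$ belong to $H^\infty$.

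To find the values of $F$ on $S$, note that $(1 + \zeta^2)\rho^{L(\zeta)}$ extends continuously to $\overline{G}$. By Mergelyan's theorem it is a uniform limit of polynomials there. Composed with $\lambda$, these polynomials converge in $H^\infty$ to $(1 + \lambda^2)F$. Consequently $F(x) = \rho^{L(\lambda(x))}$ at every $x \in S$ with $1 + \lambda(x)^2 \neq 0$. Such points are dense in $S$ by Lemma \ref{local}(i), since $\lambda$ is not constant. From \eqref{circles}, \eqref{levels} and the continuity of $F$ we conclude that
\begin{equation}\label{modF}
|F| \in \{1, \rho^2\} \text{ on } E \quad\text{and}\quad |F| \in \{\rho^{-1}, \rho\} \text{ on } S \setminus E.
\end{equation}

Next we convert this information on the modulus into information on the argument. Put $\kappa(w) = w/(1+w)^2$. Then $\kappa(1/w) = \kappa(w)$, and $|\kappa(w)| \leq 4|w|$ for $|w| \leq \frac12$. Hence
$$P(w) = \sum_{m \in \Z}\kappa(\rho^{2m}w)$$
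defines a meromorphic function on $\C \setminus \{0\}$, which satisfies
$$P(\rho^2 w) = P(1/w) = P(w) \quad\text{and}\quad P(\overline{w}) = \overline{P(w)}.$$
On the circle $|w| = \rho^j$, $j \in \Z$, we have $\overline{w} = \rho^{2j}/w$, so $P$ takes values in $\R \cup \{\infty\}$ there. If $j$ is odd, then $P = O(\rho^{-1})$ on this circle, uniformly as $\rho \to \infty$. If $j$ is even, then one term of the series lies in $\kappa(\T) = [\frac14, \infty]$, and the sum of the others is $O(\rho^{-2})$.

Fix a M\"obius transformation $T$ which maps $\R \cup \{\infty\}$ onto $\T$, with $T(\infty) = \alpha$ and $T(0) = 1$, and set $\Theta = T(\sqrt{\rho}\,P)$. Then $\Theta$ is meromorphic on $\C \setminus \{0\}$ and unimodular on all circles $|w| = \rho^j$. Given $\eps > 0$, we can choose $\rho$ so large that on these circles
\begin{equation}\label{theta}
|\Theta - \alpha| < \eps \ \text{ for even } j \quad\text{and}\quad |\Theta - 1| < \eps \ \text{ for odd } j.
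\end{equation}

Let $Q$ be the monic polynomial whose zeros are the finitely many poles of $\Theta$ in $R$, counted with multiplicity. It has no zeros on the circles $|w| = \rho^j$, so by \eqref{modF} the function $Q \circ F$ has no zeros on $S$. By (ii) there is $g \in H^\infty$ with $|g| = 1/|Q \circ F|$ on $S$. The function $Q\Theta$ is holomorphic near $R$, and is thus a uniform limit of Laurent polynomials on $R$. Therefore $(Q\Theta) \circ F$ belongs to $H^\infty$, and its value at $x \in S$ is $(Q\Theta)(F(x))$. It follows that
$$u = g \cdot (Q \circ F) \quad\text{and}\quad v = g \cdot \big((Q\Theta) \circ F\big)$$
are Shilov-inner and that $v/u = \Theta \circ F$ on $S$. By \eqref{modF} and \eqref{theta}, this quotient is within $\eps$ of the function \eqref{step}. This proves (iii).

It remains to prove (iv). Let $J$ be the linear span of $\U$. The span of all quotients of Shilov-inner functions is a self-adjoint unital subalgebra of $C(S)$. It separates points by (iii), and is hence dense by the Stone--Weierstrass theorem. Passing to a common denominator, we can write each of its elements as $\overline{u}q$ with $u \in \U$ and $q \in J$.

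Let $f \in H^\infty$ with $\|f\| < 1$, and let $0 < 2\eps < 1 - \|f\|$. Choose $u \in \U$ and $q \in J$ with $|f - \overline{u}q| < \eps$ on $S$. By (ii) there is $g \in H^\infty$ with $|g - \overline{u}q| = \eps$ on $S$. Then $\|g - f\| \leq 2\eps$ and $\|g\| < 1$. Moreover $(ug - q)/\eps$ is Shilov-inner, so $ug \in J$. Write $ug = \sum_k c_ku_k$ as a finite sum with $u_k \in \U$, and put $v = \prod_k u_k$. Then the function
$$g^* = v\overline{g} = u\sum_k \overline{c_k}\prod_{l \neq k}u_l$$
on $S$ belongs to $H^\infty$, and $\|g^*\| = \|g\| < 1$. For $|\zeta| \leq 1$ we may therefore define
$$\Phi(\zeta) = \frac{g + \zeta v}{1 + \zeta g^*} \in H^\infty.$$
If $|\zeta| = 1$, then $|g + \zeta v| = |1 + \zeta v\overline{g}|$ on $S$, so $\Phi(\zeta) \in \U$. The map $\Phi$ is holomorphic near $\overline{\D}$ with values in $H^\infty$, whence
$$g = \Phi(0) = \frac{1}{2\pi}\int_0^{2\pi}\Phi(e^{it})\,dt.$$
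The Riemann sums of this integral are convex combinations of Shilov-inner functions, and they converge in norm. As $\eps$ can be arbitrarily small, $f$ lies in the closed convex hull of $\U$. This hull thus contains the open unit ball, and (iv) follows.
\end{proof}

\begin{remark}\label{credit}
For plane domains statement (i) is the theorem of Gamelin \cite{gamelin}, and we claim no novelty in that case. On the disk, the existence statement in (ii) goes back to Nevanlinna and to Adamyan, Arov and Krein, see \cite[Chapter IV]{garnett}.

Several ideas in the proof also have earlier sources. That a solution of an extremal problem should be unimodular on the Shilov boundary is familiar from Fisher's work on the Ahlfors function \cite{fisher}. Increasing an $L^2$-norm under a constraint on the modulus is the principle of Aleksandrov's construction of inner functions \cite{aleksandrov}, see also \cite{rudin2}. The point of using Edelstein's theorem is the quantitative inequality \eqref{curved}, which allows us to work with nothing more than \eqref{peak}.

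The use of an elliptic function on an annulus in (iii) is due to Douglas and Rudin \cite{dr}. They start from an invertible outer function with two-valued modulus, which we replace by the construction with two orthogonal circles. The deduction of (iv) from (ii) and (iii) is Marshall's argument, including Bernard's averaging formula, see \cite{marshall, bgm}.
\end{remark}

\begin{remark}
Statement (i), and statement (ii) without the condition on a finite set, hold for every weak-star closed unital subalgebra of $L^\infty(\mu)$, where $\mu$ is a probability measure. One takes $\Hil = L^2(\mu)$ and $Z = \emptyset$, and no longer requires $h$ to be non-constant. A bounded sequence that converges in $L^2(\mu)$ converges weak-star, and the proof of Lemma \ref{local}(ii) applies to weak-star limits. The final contradiction in the claim comes from $\|h^N\|_2^{1/N} \to \|h\|_{L^\infty(\mu)}$. Norm closedness alone is not enough, as the disk algebra shows.
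\end{remark}

We record some direct consequences. On the disk, the second is Newman's description of the Shilov boundary \cite[Chapter 10]{hoffman}, and the third is a weak form of Carath\'eodory's approximation theorem.

\begin{corollary}\label{cor}
Let $\Omega$ be as in Theorem \ref{main}.
\begin{itemize}
\item[(i)] The Shilov-inner functions span a dense subspace of $H^\infty$ and separate the points of its maximal ideal space.
\item[(ii)] A point $x$ of the maximal ideal space lies in $S$ if and only if $|u(x)| = 1$ for all $u \in \U$.
\item[(iii)] Every $f \in H^\infty$ with $\|f\| \leq 1$ is a locally uniform limit of Shilov-inner functions.
\end{itemize}
\end{corollary}

\begin{proof}
Statement (i) follows from Theorem \ref{main}(iv). For the non-trivial implication in (ii), let $m$ be a probability measure on $S$ which represents $x$. If $|u(x)| = 1$, then $u$ is constant on the support of $m$. By (i) the support is a single point, which must be $x$. For (iii), let $(\omega_k)$ be dense in $\Omega$. Theorem \ref{main}(ii) gives $u_j \in \U$ which agrees with $(1 - \frac1j)f$ at $\omega_1, \dots, \omega_j$, and Montel's theorem shows that $u_j \to f$ locally uniformly.
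\end{proof}

\section{Properties of the Shilov boundary}\label{properties}

The Choquet boundary of a uniform algebra consists of the points whose only representing measure is the point mass. These are the generalized peak points, see \cite[Chapter II]{gamelinbook}. In general they form only a dense subset of the Shilov boundary. All measures below are regular Borel measures.

\begin{proposition}\label{choquet}
The Choquet boundary of $H^\infty(\Omega)$ is equal to $S$.
\end{proposition}

\begin{proof}
Let $m$ be a probability measure on $S$ which represents $x \in S$, and let $E$ be a clopen neighborhood of $x$. By Remark \ref{moduli} there is $f \in H^\infty$ with $|f| = 1$ on $E$ and $|f| = \frac12$ on $S \setminus E$. Then
$$1 = |f(x)| \leq m(E) + \tfrac12\,m(S \setminus E),$$
so $m(E) = 1$. Since the clopen sets form a base, $m$ is the point mass at $x$.
\end{proof}

A sequence $(x_k)$ of distinct points of $S$ is called \emph{interpolating} if every bounded sequence of numbers has the form $(f(x_k))$ with $f \in H^\infty$. For the disk, the following characterization is due to Hoffman \cite[Chapter 10]{hoffman}.

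\begin{proposition}\label{interp}
A sequence of distinct points of $S$ is interpolating if and only if it is discrete in its relative topology.
\end{proposition}

\begin{proof}
Necessity is seen by interpolating the unit vectors. Conversely, let $(x_k)$ be discrete. By Theorem \ref{main}(i), each $x_k$ has a clopen neighborhood containing no other point of the sequence. Removing from each of these the preceding ones, we obtain pairwise disjoint clopen neighborhoods $E_k$. Choose $f_k \in H^\infty$ with
$$f_k(x_k) = 1, \qquad |f_k| = 1 \text{ on } E_k, \qquad |f_k| = 2^{-k-1} \text{ on } S \setminus E_k .$$
For $a = (a_k) \in \ell^\infty$, the partial sums of $\sum_k a_kf_k$ have norm at most $\frac32\|a\|_\infty$. As $a$ is arbitrary, this gives $\sum_k|f_k| \leq \frac32$ on $\Omega$. The series therefore converges boundedly and pointwise on $\Omega$ to a function $f_a \in H^\infty$.

On $E_k$, all partial sums of length at least $k$ differ from $a_kf_k$ by at most $\frac12\|a\|_\infty$. By Lemma \ref{local}(ii) the same is true of $f_a$. Hence the linear operator $a \mapsto (f_a(x_k))_k$ on $\ell^\infty$ is within distance $\frac12$ of the identity, and so it is onto.
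\end{proof}

So far $S$ behaves as in Theorem \ref{disk}, and one might expect it always to be the maximal ideal space of some $L^\infty$-space. We show that this fails for the most familiar domains in several variables.

For the rest of the section let $\Omega$ be the unit ball or the unit polydisk in $\C^n$, $n \geq 2$, and let $\Gamma$ be the unit sphere or the torus $\T^n$, respectively. Radial limits embed $H^\infty$ isometrically into $L^\infty(\Gamma)$. The restrictions of the characters of $L^\infty(\Gamma)$ thus form a closed boundary, which contains $S$. In particular, the coordinate functions define a continuous map $z\colon S \to \Gamma$. Let $Y = \Gamma/\T$ be the space of circles $[\zeta] = \{t\zeta : t \in \T\}$. It is a compact manifold of positive dimension, and we define $\pi\colon S \to Y$ by $\pi(x) = [z(x)]$.

For $f \in H^\infty$ and $\zeta \in \Gamma$ we have
\begin{equation}\label{slice}
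\sup_{t \in \D}|f(t\zeta)| \leq \max_{\pi^{-1}([\zeta])}|f| .
\end{equation}
Indeed, the linear function $\ell(z) = \langle z, \zeta\rangle/|\zeta|^2$ has norm one, and $\pi^{-1}([\zeta])$ is the subset of $S$ on which $|\ell| = 1$. So $\|f\ell^N\|$ tends to the right-hand side of \eqref{slice} as $N \to \infty$. On the other hand $\ell(t\zeta) = t$, and the maximum principle shows that the left-hand side equals $\sup_{t \in \D}|t^Nf(t\zeta)| \leq \|f\ell^N\|$.

The next proof uses a dense family of such slices, in the manner of Range \cite{range} and Rudin \cite[Chapters 12 and 13]{rudin2}.

\begin{proposition}\label{nothyper}
Let $\Omega$ be the unit ball or the unit polydisk in $\C^n$, $n \geq 2$. If $A \subset Y$ is closed and nowhere dense, then $\pi^{-1}(A)$ is nowhere dense in $S$. Every probability measure on $S$ is concentrated on a meager set, and $S$ is not homeomorphic to the maximal ideal space of $L^\infty(\mu)$ for any $\sigma$-finite measure $\mu$.
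\end{proposition}

\begin{proof}
Suppose that $\pi^{-1}(A)$ contains a non-empty open set, and let $h$ peak in it. By \eqref{slice} we have $|h(t\zeta)| \leq \frac12$ whenever $t \in \D$ and $[\zeta] \notin A$. These $\zeta$ are dense in $\Gamma$, so the inequality holds for all $\zeta \in \Gamma$. The maximum principle gives $\|h\| \leq \frac12$, a contradiction.

Now let $m$ be a probability measure on $S$. Its image $\pi_*m$ has at most countably many atoms, so $Y$ contains a countable dense set of measure zero. Hence there are dense open sets $O_k \subset Y$ with $\pi_*m(O_k) < 1/k$. The measure $m$ is concentrated on the union of the nowhere dense sets $\pi^{-1}(Y \setminus O_k)$.

Finally, a non-zero $\sigma$-finite measure $\mu$ is equivalent to a probability measure. The latter induces a probability measure on the maximal ideal space of $L^\infty(\mu)$ which vanishes on all closed nowhere dense sets, see \cite[Chapter I]{gamelinbook}. We have just seen that $S$ carries no such measure.
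\end{proof}

\begin{remark}
Proposition \ref{nothyper} says that $S$ is not hyperstonean for these domains. The recent preprint \cite[Section 6]{maletzki} states an analogue of Proposition \ref{interp} for second duals of uniform algebras, together with the assertion that their Shilov boundaries are hyperstonean. We use neither statement. Since $H^\infty$ of the ball is a direct summand of the second dual of the ball algebra, Proposition \ref{nothyper} indicates that the latter assertion needs additional hypotheses.
\end{remark}

We close with two examples which show that Theorem \ref{main} cannot be brought closer to its classical form.

\begin{example}\label{noninv}
Let $\psi\colon Y \to (0,\infty)$ be continuous and not constant. By Remark \ref{moduli} there is $f \in H^\infty$ with $|f| = \psi \circ \pi$ on $S$. No such $f$ is invertible in $H^\infty$. Otherwise \eqref{slice}, applied to $f$ and to $1/f$, would give $|f(0)| = \psi([\zeta])$ for every $\zeta \in \Gamma$.
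\end{example}

\begin{example}
Let $\Omega = \D^n$, and let $A \subset Y$ be closed, nowhere dense and of positive Haar measure. Put $\psi(\zeta) = \frac12$ if $[\zeta] \in A$, and $\psi(\zeta) = 1$ otherwise. This function is positive, bounded and lower semicontinuous on $\T^n$. By a theorem of Rudin \cite[Section 3.5]{rudin1}, every such function agrees almost everywhere with the modulus of the radial limits of some $f \in H^\infty$.

The function $f$ is not inner. However, if $x \in S$ and $\pi(x) \notin A$, then $\psi = 1$ near $z(x)$. As $x$ extends to a character of $L^\infty(\T^n)$, it follows that $|f(x)| = 1$. These points are dense in $S$ by Proposition \ref{nothyper}, so $f$ is Shilov-inner. The class $\U$ is thus strictly larger than the class of inner functions, which reconciles Theorem \ref{main}(iv) with the result of Kon \cite{kon}.
\end{example}

\section*{Conclusion}

Theorem \ref{main} shows that the extremal disconnectedness of the Shilov boundary depends neither on planarity nor on the dimension. The same is true of the theorems of Douglas--Rudin and Marshall, once unimodularity is required on the Shilov boundary rather than almost everywhere.

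The part of Theorem \ref{disk} that is really lost in several variables is the description of $S$ by a measure. By Theorem \ref{main}(i) the clopen subsets of $S$ always form a complete Boolean algebra, but by Proposition \ref{nothyper} this is not a measure algebra for the ball or the polydisk. We do not know a concrete description of it, even for the bidisk.

\end{document}
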